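\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{remark}
\newtheorem{prob}{Problem}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}

\title{Finitude of Physical Measures for Typical Random Products of Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

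\begin{abstract}
We study random products of finitely many, and at least two, diffeomorphisms or local diffeomorphisms of a closed manifold, and prove the counterpart of Palis' finitude conjecture for them. In every dimension, and for every $1\leq r\leq\infty$, a $C^r$-dense and prevalent set of such systems has finitely many ergodic stationary measures. From \emph{every} initial point, almost every random orbit equidistributes towards one of them. No hyperbolicity, invariant volume or absolutely continuous noise is assumed. We also obtain a stretched exponential speed of convergence and a form of statistical stability.
\end{abstract}

\section{Introduction}

A dynamical system is understood statistically once we have a finite list of measures accounting for the time averages of almost all its orbits. Palis \cite{P} conjectured that systems admitting such a list are dense. This paper treats the same question for random products. We are given maps $g_1,\ldots,g_\ell$ of a closed manifold $M$, with $\ell\geq2$, and at each step we apply one of them, chosen independently with fixed probabilities. A sequence of choices $w$ and a point $x$ determine an orbit $x_0=x,x_1,x_2,\ldots$ A probability $\nu$ on $M$ is \emph{physical} if its \emph{basin}
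\[
\mathcal{B}(\nu)=\Big\{(w,x):\ \frac1n\sum_{t=0}^{n-1}\delta_{x_t}\to\nu\ \text{ weakly}\Big\}
\]
has positive measure for the product of the Bernoulli and Lebesgue measures. As in \cite{A}, the problem splits into several questions.

\begin{description}
\item[Existence and finitude] Is the set of physical measures non-empty and finite?
\item[No holes] Do their basins account for almost every orbit?
\item[Stability] How do they react to a change of the maps, or to additional noise?
\end{description}

For a single diffeomorphism, the conjecture has to contend with the coexistence of infinitely many sinks \cite{N,Be}. At the other extreme, when the transition probabilities are absolutely continuous, finitude holds in great generality \cite{BK,Ar,BNNT}. Finitely many maps lie in between. The law of $x_n$ is then purely atomic, and finitude can fail: a pair of toral automorphisms has infinitely many finite orbits. DeWitt and Dolgopyat \cite[\S1.2.3]{DD} put forward the description of generic random systems as a counterpart to the conjectures of Smale and Palis.

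For finitely many maps, finitude is known in dimension one, by Kleptsyn, Volk \cite{KV} for generic systems on the interval and by Malicet \cite{M} for circle homeomorphisms without a common invariant measure. In higher dimension the available results need hypotheses on the dynamics. Barrientos, Malicet \cite{BM} assume that all stationary measures have negative exponents. The rigidity theorems of \cite{BR,BEFR} classify stationary measures under hyperbolicity and non-degeneracy conditions. For conservative systems which are coexpanding on average, volume has finitely many ergodic components \cite{DD}. B\'enard, Zhang \cite{BZ} obtain a unique atom-free stationary measure for nearly conservative systems satisfying gap, pinching and ergodicity conditions. As far as we know, denseness of finitude had not been established even on surfaces.

Here we make no hypothesis on the dynamics. For almost every system, in a sense which implies $C^r$-denseness, we prove:
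\begin{itemize}
\item There are finitely many ergodic stationary measures, and all are physical.
\item Their supports are disjoint and are precisely the minimal sets.
\item From every point, almost every orbit lies in one of the basins and converges to the corresponding support.
\item Up to a period, the law of $x_n$ converges at a stretched exponential rate.
\item Within certain closed classes, which together contain almost every system, the number of physical measures is upper semi-continuous, and the measures vary continuously where it is constant.
\end{itemize}

The argument has parallels with Andersson's work \cite{A} on mostly contracting systems, the model for Theorem E. There, measures are replaced, up to a small error in total variation, by \emph{admissible} ones, that is, averages of smooth measures on small discs. One then shows that sufficiently close discs feed the same basin, at a uniform scale, and semi-continuity follows by compactness. In \cite{A} the discs come from the unstable direction and the uniform scale from large stable manifolds. We have neither. Our analogues of admissible measures arise by letting the parameters of the system vary, and a law of large numbers shows that one typical system, with its many branches, imitates them. Large stable manifolds are replaced by a matching of orbits with \emph{different} itineraries.

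Several other ingredients have precedents. Random perturbations on all scales were used by Tsujii \cite{T}, perturbations along weakly recurrent orbits by Kaloshin, Hunt \cite{KH}, and second moments over a parameter by Peres, Solomyak \cite{PS}. The averaging in Section \ref{coal} is related to Wyner's soft covering argument \cite{W}, and its outcome is a quantitative form of the asymptotic strong Feller property of Hairer, Mattingly \cite{HM}.

\section{Preliminary notions and statement of results}

Let $M$ be a closed Riemannian manifold of dimension $d\geq1$, with normalised volume $m$. Fix $1\leq r\leq\infty$, an integer $\ell\geq2$ and a probability vector $(p_1,\ldots,p_\ell)$ with positive entries. A \emph{system} is a tuple $g=(g_1,\ldots,g_\ell)$ of $C^r$ local diffeomorphisms of $M$.

We write $\PP$ and $\EE$ for probability and expectation over words $w=(w_1,w_2,\ldots)$ with independent letters of law $(p_i)$, and also over several independent words. The \emph{path} of $x$ under $w$ is given by $x_0=x$, $x_t=g_{w_t}(x_{t-1})$. Let $P\varphi=\sum_ip_i\,\varphi\circ g_i$, let $P_*$ be the dual operator on measures, and let $P^n(x,\cdot)$ be the law of $x_n$. A probability $\nu$ is \emph{stationary} if $P_*\nu=\nu$, and \emph{ergodic} if it is extreme among these. A \emph{minimal set} is a minimal non-empty closed set mapped into itself by every $g_i$. The symbol $\|\cdot\|$ denotes the supremum norm of functions and the total variation norm of measures.

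\subsection{Typical systems}

In Section \ref{pert} we construct a probability space $(\Omega,\lambda)$ and, for each $\omega\in\Omega$, $C^\infty$ diffeomorphisms $H_1^\omega,\ldots,H_\ell^\omega$ of $M$. The construction does not depend on the system, and can be arranged so that all the $H_i^\omega$ lie in any prescribed $C^\infty$ neighbourhood of the identity. Given a system $f$, put
\[
f^\omega=(f_1\circ H_1^\omega,\ldots,f_\ell\circ H_\ell^\omega).
\]
We say that a property holds for \emph{almost every system} if, for \emph{every} system $f$, it holds for $f^\omega$ for $\lambda$-almost every $\omega$. This is prevalence in the sense of \cite{HSY}, with composition in place of translation.

\begin{thmA}
Almost every system has a finite number of ergodic stationary measures $\nu_1,\ldots,\nu_N$. Moreover:
\begin{enumerate}
\item Their supports are pairwise disjoint, and are precisely the minimal sets.
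\item For every $x\in M$ and $\PP$-almost every $w$ there is $i$ such that $(w,x)\in\mathcal{B}(\nu_i)$ and $\dist(x_n,\supp\nu_i)\to0$.
\item The function $\beta_i(x)=\PP\{w:(w,x)\in\mathcal{B}(\nu_i)\}$ is continuous and equals $1$ on $\supp\nu_i$. In particular, the $\nu_i$ are precisely the physical measures.
\end{enumerate}
\end{thmA}

If the $f_i$ are diffeomorphisms, so are the maps in $f^\omega$. Hence:

\begin{corB}
For $1\leq r\leq\infty$ and $\ell\geq2$, the tuples satisfying the conclusions of Theorem A are dense in $\Diff^r(M)^\ell$, and also among $\ell$-tuples of $C^r$ local diffeomorphisms.
\end{corB}

\subsection{Speed of convergence}

Let $\|\varphi\|_{\Lip}=\|\varphi\|+\Lip(\varphi)$ and $\gamma=30^{-9}$. We have not tried to optimise $\gamma$.

\begin{thmC}
For almost every system there are probabilities $\mu_1,\ldots,\mu_s$ with pairwise disjoint supports, continuous functions $h_1,\ldots,h_s\geq0$, an integer $q\geq1$ and $C>0$ such that
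\[
\Big|P^{qn}\varphi(x)-\sum_{j=1}^sh_j(x)\int\varphi\,d\mu_j\Big|\leq Ce^{-n^\gamma}\|\varphi\|_{\Lip}
\]
for all $x\in M$, $n\geq0$ and Lipschitz $\varphi$. The $\mu_j$ are permuted by $P_*$, and the $\nu_i$ are their averages over the cycles.
\end{thmC}

\begin{corD}
Let $M$ be connected. For almost every system, if some stationary measure $\nu$ has full support, then it is the only stationary measure, and $P^n(x,\cdot)\to\nu$ for every $x$.
\end{corD}

\begin{proof}
The disjoint closed sets $\supp\mu_j$ cover $M$, so $s=1$. Apply Theorem C to $\varphi,P\varphi,\ldots,P^{q-1}\varphi$.
\end{proof}

\subsection{Statistical and stochastic stability}

In Section \ref{coal} we define an increasing sequence of classes of systems $\C_0\subset\C_1\subset\cdots$, each closed in the $C^0$ topology. We prove that almost every system lies in one of them, and that all their members satisfy the conclusions of Theorems A and C. The next result is modelled on Theorem B of \cite{A}.

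\begin{thmE}
Fix $k\geq0$ and give $\C_k$ the $C^0$ topology.
\begin{enumerate}
\item The number $N$ of physical measures is bounded and upper semi-continuous on $\C_k$.
\item On any subset of $\C_k$ where $N$ is constant, the measures $\nu_i$ vary continuously in the weak topology, and the functions $\beta_i$ in the uniform topology, up to relabelling.
\end{enumerate}
\end{thmE}

Stochastic stability in the sense of \cite{A} follows at once from Theorem A. Suppose that each step is followed by a random displacement of size at most $\epsilon$. The resulting operators satisfy $\|P_\epsilon\varphi-P\varphi\|\to0$ for continuous $\varphi$. So any limit of their stationary measures is stationary for $P$, and is therefore a convex combination of physical measures.

\subsection{Some remaining problems}

We obtain a dense and prevalent set. We do not prove that it is open, or residual.

\begin{prob}
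Does finitude hold on an open and dense set of systems?
\end{prob}

\begin{prob}
Does Theorem A extend to maps with critical points? Is the convergence in Theorem C typically exponential?
\end{prob}

\section{Toolbox}

In this section and the next, a system $f$ is fixed and $g=f^\omega$. Constants denoted by $C$ do not depend on $\omega$.

\subsection{The perturbations}\label{pert}

Fix a finite atlas with bounded derivatives and a large integer $b_*$. For each \emph{level} $b\geq b_*$ put $s_b=2^{-b}/10$ and take a maximal $s_b$-separated subset of $M$. Let $\Q_b$ be its Voronoi partition into Borel \emph{cells}. A cell $Q$ with centre $z_Q$ satisfies $B(z_Q,s_b/2)\subset Q\subset\overline B(z_Q,s_b)$. Thus $0<m(Q)\leq C2^{-db}$ and $\#\Q_b\leq C2^{db}$, and a ball of radius $3\cdot2^{-b}$ meets at most $C$ cells. Put
\[
Q^+=B(z_Q,2s_b),\qquad R_Q=B(z_Q,5s_b).
\]
The diameter of $R_Q$ is at most $2^{-b}$.

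Choose a smooth function $\chi_Q$ equal to $1$ on $B(z_Q,3s_b)$ and supported in $B(z_Q,4s_b)$, with $C^j$ norms at most $C_j2^{jb}$. For $\tau\in[-2^{-b^2},2^{-b^2}]^d$ define $h_{Q,\tau}$ by $z\mapsto z+\chi_Q(z)\tau$ in a chart containing $R_Q$, and by the identity elsewhere.

A point $\omega\in\Omega$ is a choice of such a \emph{parameter} $\tau_{i,Q}$ for every letter $i$ and every cell $Q$ of every level. Under $\lambda$ the parameters are independent and uniformly distributed. Let $H_i^b$ be the composition of the $h_{Q,\tau_{i,Q}}$, $Q\in\Q_b$, in some fixed order. Near any point only a bounded number of factors act, so $H_i^b$ is within $C_j2^{jb-b^2}$ of the identity in $C^j$. These bounds are summable in $b$, so
\[
H_i^\omega=\lim_{b\to\infty}H_i^{b_*}\circ H_i^{b_*+1}\circ\cdots\circ H_i^b
\]
exists in $C^\infty$, and tends to the identity uniformly in $\omega$ as $b_*\to\infty$. We take $b_*$ so large that all partial compositions are $2$-bi-Lipschitz diffeomorphisms, and that the factors of level at least $b$ together move points by less than $s_b$.

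\begin{lemma}\label{one}
There are $L\geq2$ and $C_0\geq1$ such that, with $\Lambda_b=C_02^{db^2}$, the following hold for all $\omega$, $i$, $b$ and $Q\in\Q_b$.
\begin{enumerate}
\item[(a)] $g_i$ is $L$-Lipschitz and $(g_i)_*m\leq Lm$.
\item[(b)] Altering the parameters of level $b$ moves $g_i$ by at most $C_02^{-b^2}$.
\item[(c)] If $z\notin R_Q$, then $g_i(z)$ does not depend on $\tau_{i,Q}$.
\item[(d)] Let $\sigma_z$ be the law of $g_i(z)$ when $\tau_{i,Q}$ is random and the other parameters are fixed. For $z,z'\in Q^+$,
\[
\sigma_z\leq\Lambda_bm,\qquad\|\sigma_z-\sigma_{z'}\|\leq\Lambda_b\dist(z,z').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Items (a) and (b) follow from the bounds above, since $f_i$ is a local diffeomorphism of a compact manifold. Write $g_i=U\circ h_{Q,\tau}\circ V$, where $\tau=\tau_{i,Q}$ and $U,V$ do not depend on $\tau$. The map $V$ is $2$-Lipschitz and moves points by less than $s_b$, which gives (c). If $z\in Q^+$, then $h_{Q,\tau}(Vz)=Vz+\tau$ is uniformly distributed in a cube of side $2\cdot2^{-b^2}$ centred at $Vz$. As $U_*m\leq Cm$, and $U_*$ does not increase total variation, (d) follows.
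\end{proof}

For $n\geq1$ and $b\geq b_*$ we fix an $L^{-n}2^{-b}$-dense set $\N_{n,b}\subset M$ with at most $C(L^n2^b)^d$ points. Moving a starting point to the nearest point of $\N_{n,b}$ moves its paths of length $n$ by at most $2^{-b}$.

\subsection{An interlude on the strategy}

This subsection is only motivation. The measures $\sigma_z$ play the part of the simple admissible measures of \cite{A}. They are smooth and depend continuously on $z$ in total variation. However, they describe a random \emph{parameter}, whereas our system is chosen once and for all.

The two points of view meet at places which a family of paths visits exactly once. The parameter located there can be resampled without disturbing any other step. We use this twice. First we show that, at a given resolution, $P^n(z,\cdot)$ is essentially dominated by a multiple of a measure independent of $z$. The multiple is large, but much smaller than the number of branches leaving a point. A law of large numbers then allows us to replace these branches by an average of the $\sigma_z$, and this average hardly changes when the starting point is moved slightly.

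\subsection{Solitary points}

Consider finitely many finite paths $(x_t^j)$. The point $x_t^j$ is \emph{$\delta$-solitary} if $\dist(x_t^j,x_{t'}^{j'})>\delta$ for all $(j',t')\neq(j,t)$. Put $\theta(T)=\exp(-T^{1/3})$.

\begin{defn}
The system $g$ is \emph{$(T,b)$-transient} if, for all $x,y\in M$,
\begin{align}
&\PP\{\dist(x_T,y)\leq2\cdot2^{-b}\}\leq\theta(T),\label{T1}\\
&\PP\{\dist(x_T,x_t)\leq2^{-b}\text{ for some }t\in[0,2T],\ t\neq T\}\leq1/2.\label{T2}
\end{align}
\end{defn}

By the Markov property, (\ref{T1}) then holds with $x_t$ in place of $x_T$ for every $t\geq T$.

\begin{lemma}\label{solitary}
There is $T_*$ with the following property. Suppose $g$ is $(T,b)$-transient, $T\geq T_*$, $n\geq T^5$, and $S\subset M$ is a finite set with
\[
2n(\#S+n)\,\theta(T)\leq1.
\]
Then for every $x$, with probability at least $1-e^{-\sqrt n}$, there is $t\leq n-T$ such that $x_t$ is at distance greater than $2^{-b}$ from $S$ and from all $x_{t'}$ with $t'\leq n$, $t'\neq t$.
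\end{lemma}

\begin{proof}
Let $\delta=2^{-b}$ and $B=\lfloor n/2T\rfloor$. Consider the blocks of time $[2Ti,2T(i+1)]$, $0\leq i<B$. Call the midpoint $t$ of a block \emph{promising} if $x_t$ is more than $\delta$ away from the other points of the block. By (\ref{T2}) this has probability at least $1/2$, given the letters preceding the block. By Hoeffding's inequality, at least $B/4$ midpoints are promising, except with probability $e^{-B/8}$.

Call $t\in[T,n]$ a \emph{return} if $x_t$ is within $2\delta$ of $S\cup\{x_{t'}:t'\leq t-T\}$. Given the first $t-T$ letters, this has probability at most $(\#S+n)\theta(T)\leq1/2n$. Let $j=\lfloor B/8T\rfloor$. If there are at least $jT$ returns, then $j$ of them are congruent modulo $T$, and this has probability at most $n^j(2n)^{-j}=2^{-j}$. Since $n/T^2\geq n^{3/5}$, we have $e^{-B/8}+2^{-j}\leq e^{-\sqrt n}$ when $T_*$ is large.

Outside these two events there are fewer than $B/8$ returns, so more than $B/8$ promising midpoints are not returns. The corresponding points are more than $2\delta$ apart. Such a midpoint $t$ can fail to have the required property only if $\dist(x_t,x_{t'})\leq\delta$ for some $t'>t+T$. Then $t'$ is a return, and different $t$ give different $t'$. So they cannot all fail.
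\end{proof}

\subsection{Comparison with the iterates of Lebesgue measure}

Let
\[
\pi_n=\frac1n\sum_{t=0}^{n-1}P_*^tm.
\]
This probability depends on $\omega$, is positive on every cell, and satisfies $\pi_n\leq L^nm$. Given $z$ and $n$, call a cell $E$ \emph{heavy} if $P^n(z,E)\geq2ne^{-\sqrt n}$, and \emph{light} otherwise.

\begin{prop}\label{compare}
For almost every $\omega$ there is $n_0$ such that the following holds. Suppose $g$ is $(T,b)$-transient, $T\geq T_*$, $n\geq\max\{n_0,T^5\}$ and $10n^3\theta(T)\leq1$. Then for every level $b'$ and every $z\in\N_{n,b'}$,
\begin{equation}\label{chi}
\sum_{E\in\Q_{b'}\ \mathrm{heavy}}\frac{P^n(z,E)^2}{\pi_n(E)}\leq n^3\Lambda_b^2\,2^{(d+1)b'/n}.
\end{equation}
\end{prop}

\begin{proof}
Fix $n,b,b',z$, with no assumption on $g$ for the moment. Take $2n$ independent words $w^1,\ldots,w^n,v^1,\ldots,v^n$ of length $n$, and consider their paths from $z$. Let $E_j\in\Q_{b'}$ be the cell where the path of $w^j$ ends. Let $\mathcal S$ be the event that, for every $j$, the path of $v^j$ ends in $E_j$ and has a point, at some time $t_j<n$, which is $2^{-b}$-solitary among the $2n$ paths. Define
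\[
Z(\omega)=\EE\Big[1_{\mathcal S}\prod_{j=1}^n\frac1{\pi_n(E_j)}\Big].
\]

\begin{description}\item[Step 1] We show that $\int Z\,d\lambda\leq(n^2\Lambda_b)^n$.\end{description}

There are $n^n$ choices of the times $t_j$. Fix one, and fix also the words $w^j$ and the first $t_j+1$ letters of each $v^j$. It suffices to bound by $(n\Lambda_b)^n$ the resulting integral over $\omega$ and the remaining letters.

Let $\mathbf Q=(Q_1,\ldots,Q_n)$ be distinct cells of level $b$, and put $R=\bigcup_jR_{Q_j}$. Let $\tau_j$ be the parameter attached to the letter $v^j_{t_j+1}$ and the cell $Q_j$, and put $\tau=(\tau_1,\ldots,\tau_n)$. Let $A_{\mathbf Q}$ be the set of $\omega$ for which, for every $j$,
\begin{itemize}
\item the path of $w^j$ avoids $R$;
\item the path of $v^j$ avoids $R$ before time $t_j$, and at time $t_j$ lies in $Q_j$ and in no $R_{Q_{j'}}$ with $j'\neq j$.
\end{itemize}
By Lemma \ref{one}(c) and induction on time, altering $\tau$ changes none of these pieces of paths when $\omega\in A_{\mathbf Q}$. So $A_{\mathbf Q}$ does not depend on $\tau$, and neither do the cells $E_j$ on $A_{\mathbf Q}$. The sets $A_{\mathbf Q}$ are pairwise disjoint. If the points at times $t_j$ are all solitary, then $A_{\mathbf Q}$ holds for the cells containing them, and the path of $v^j$ also avoids $R$ after time $t_j$.

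On $A_{\mathbf Q}$, let $y_j$ be the point of the path of $v^j$ at time $t_j+1$. Let $F_j(y)$ be the probability that a path of length $n-t_j-1$ from $y$ avoids $R$ and ends in $E_j$. The integral to be bounded is at most
\begin{equation}\label{sumQ}
\sum_{\mathbf Q}\int_{A_{\mathbf Q}}\prod_{j=1}^n\frac{F_j(y_j)}{\pi_n(E_j)}\,d\lambda.
\end{equation}
Fix all parameters other than $\tau$. The function $F_j$ does not depend on $\tau$. The measure $\pi_n$ does, but for every value of $\tau$ we have
\[
\int F_j\,dm\leq(P_*^{n-t_j-1}m)(E_j)\leq n\,\pi_n(E_j).
\]
The point $y_j$ depends only on $\tau_j$, so the $y_j$ are independent, with laws bounded by $\Lambda_bm$. If some $\int F_j\,dm$ vanishes, the integrand in (\ref{sumQ}) vanishes almost surely. Otherwise it is at most $\prod_j\big(nF_j(y_j)/\int F_j\,dm\big)$, whose mean over $\tau$ is at most $(n\Lambda_b)^n$. As $\sum_{\mathbf Q}\lambda(A_{\mathbf Q})\leq1$, the claim follows.

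\begin{description}\item[Step 2] We pass to an almost sure bound.\end{description}

By Step 1, the series
\[
\sum_{n,b,b'}\frac{2^{-n-b-b'}}{\#\N_{n,b'}}\sum_{z\in\N_{n,b'}}\frac{Z}{(n^2\Lambda_b)^n}
\]
has finite integral. So for almost every $\omega$ there is $C(\omega)$ such that
\[
Z\leq C(\omega)\,2^{n+b+b'}(L^n2^{b'})^d(n^2\Lambda_b)^n
\]
for all $n,b,b'$ and $z\in\N_{n,b'}$. Since $2^b\leq\Lambda_b$, it follows that $(2Z)^{1/n}$ is at most the right hand side of (\ref{chi}) once $n\geq n_0(\omega)$.

\begin{description}\item[Step 3] We bound $Z$ from below, using transience.\end{description}

Fix $w^1,\ldots,w^n$ for which all the $E_j$ are heavy. Draw the $v^j$ independently, each conditioned to end in $E_j$. Apply Lemma \ref{solitary} to $v^j$, with $S$ the set of at most $4n^2$ points of the other paths. The conditional probability that its path has no solitary point before time $n$ is at most $e^{-\sqrt n}/P^n(z,E_j)\leq1/2n$. So $\mathcal S$ has conditional probability at least $1/2$, and
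\[
Z\geq\frac12\Big(\sum_{E\ \mathrm{heavy}}\frac{P^n(z,E)^2}{\pi_n(E)}\Big)^n.
\]
Together with Step 2, this proves (\ref{chi}).
\end{proof}

\subsection{Almost every system is transient}

We need transience on scales which are not too small compared with the time $T$. We first obtain it on an uncontrolled scale, and then improve it by induction.

\begin{lemma}\label{start}
For almost every $\omega$ and every large $T$, there is $b$ such that $g$ is $(T,b)$-transient, with $1/4$ in place of $1/2$ in (\ref{T2}).
\end{lemma}

\begin{proof}
Given $x$, form the directed graph whose vertices are the points reachable from $x$, with an edge $(y,i)$ from $y$ to $g_i(y)$ for each vertex $y$ and letter $i$. Choose a spanning tree directed away from $x$. We claim that almost surely, for every $x$, at most one edge lies outside the tree.

Suppose $(y_1,i_1)$ and $(y_2,i_2)$ are two such edges. Take a finite subtree containing $x$ and the ends of both edges, and a level $b$ such that its vertices are more than $2^{-b}$ apart. Let $Q_j\in\Q_b$ contain $y_j$. The parameters $\tau_j=\tau_{i_j,Q_j}$ are two different coordinates of $\omega$; let $g^\circ$ be the system obtained by setting both to zero. By Lemma \ref{one}(c), $g$ and $g^\circ$ agree on the edges of the subtree. Hence there are compositions $U_j,V_j$ of the maps of $g^\circ$ with
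\begin{equation}\label{cycle}
g_{i_j}(U_j(x))=V_j(x),\qquad j=1,2.
\end{equation}
Moreover $x$ belongs to the set $X$ of points such that $U_j(x)\in Q_j$ for $j=1,2$ and, in case $i_1=i_2$, also $U_1(x)\notin R_{Q_2}$ and $U_2(x)\notin R_{Q_1}$.

There are countably many choices of the letters, cells and words involved. Fix one, and fix all parameters except $\tau_1,\tau_2$. Cover $X$ by $O(\eta^{-d})$ balls of radius $\eta$ centred in $X$. If (\ref{cycle}) has a solution in a ball, then it holds up to $O(\eta)$ at the centre. By Lemma \ref{one}(c,d), this has probability $O(\eta^{2d})$. Letting $\eta\to0$ proves the claim.

Let $\bar p=\max p_i<1$. A word of length $T$ is determined by the end point of its path from $x$ and the number of times the path uses the exceptional edge. Hence
\[
\PP\{x_T=y\}\leq(T+1)\bar p^{\,T}\quad\text{for all }x,y.
\]
Every closed path in the graph winds around one and the same cycle. If $x_T=x_t$ with $0<|t-T|\leq T$, this cycle contains $x_T$ and has at most $T$ vertices. The probability of this is at most $T(T+1)\bar p^{\,T}$.

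For large $T$ these two bounds are smaller than $\theta(T)$ and $1/4$. Suppose one of the required inequalities failed for arbitrarily large $b$. We could then pass to a subsequence along which the points converge and the finite set of offending words is constant, and contradict the corresponding bound in the limit.
\end{proof}

From now on we use the sequences
\[
T_k=2^{30^k},\qquad b_k=T_k^2,\qquad\delta_k=2^{-b_k}.
\]
Thus $T_{k+1}=T_k^{30}$. For fixed $j$, the number $T_{k+j}$ is a fixed power of $T_k$, and so is negligible compared with $\exp(T_k^a)$ for any $a>0$.

\begin{prop}\label{transient}
For almost every $\omega$, the system $g$ is $(T_k,b_k)$-transient for all large $k$.
\end{prop}

\begin{proof}
Take $k_0$ large, depending on $\omega$, and apply Lemma \ref{start} with $T=T_{k_0}$. We may take the resulting level $c_{k_0}$ to be at least $b_{k_0}$. Define $c_{k+1}=\max\{c_k^3,b_{k+1}\}$. Since $b_{k+1}=b_k^{30}$, we have $c_k=b_k$ for all large $k$. So it suffices to show by induction that $g$ is $(T_k,c_k)$-transient for $k\geq k_0$.

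Suppose this is known up to $k$. Apply Proposition \ref{compare} with $T=T_k$, $b=c_k$, $n=T_{k+1}$ and $b'=c_{k+1}$. For $z\in\N_{n,b'}$, a heavy cell $E\in\Q_{b'}$ would satisfy
\[
P^n(z,E)^2\leq CL^n2^{-db'}\cdot n^3\,2^{2d(b')^{2/3}}\,2^{(d+1)b'/n}\leq2^{-b'/2},
\]
because $\pi_n\leq L^nm$, $b'\geq n^2$ and $n$ is large. This contradicts heaviness, so all cells are light. Moving $x$ to $\N_{n,b'}$, we get for all $x,y$
\[
\PP\{\dist(x_n,y)\leq2\cdot2^{-b'}\}\leq Cne^{-\sqrt n}\leq\theta(n),
\]
which is (\ref{T1}).

For (\ref{T2}), consider the times $t\neq n$ in $[0,2n]$. Those with $|t-n|\leq T_{k_0}$ contribute at most $1/4$, by Lemma \ref{start} and the Markov property at time $n-T_{k_0}$. Those with $T_j<|t-n|\leq T_{j+1}$, where $k_0\leq j\leq k$, contribute at most $2T_{j+1}\theta(T_j)$, as one sees by conditioning on the earlier of the two points. For large $k_0$ these terms add up to less than $1/4$.
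\end{proof}

\begin{cor}\label{dominated}
Let $D_k$ be the set of $\omega$ such that, for all $n\in[T_{k+5},T_{k+8}]$ and $z\in\N_{n,b_{k+4}}$, the cells of level $b_{k+4}$ satisfy
\[
\sum_{E\ \mathrm{heavy}}\frac{P^n(z,E)^2}{\pi_n(E)}\leq\exp(T_k^5),\qquad
\sum_{E\ \mathrm{light}}P^n(z,E)\leq\exp(-T_k^2).
\]
Almost every $\omega$ belongs to $D_k$ for all large $k$.
\end{cor}

\begin{proof}
Apply Proposition \ref{compare} with $T=T_k$, $b=b_k$ and $b'=b_{k+4}\leq n^{1/15}$. The first bound follows since $\Lambda_b=C_02^{dT_k^4}$. The second sum is at most $C2^{db'}\cdot2ne^{-\sqrt n}$.
\end{proof}

\section{Coalescence of nearby orbits}\label{coal}

We now state the property which takes the place of large stable manifolds. Put
\[
\rho_k=5\delta_{k+3},\qquad\epsilon_k=e^{-T_k},\qquad
\osc_k\varphi=\sup_{\dist(x,y)\leq\rho_k}|\varphi(x)-\varphi(y)|.
\]

\begin{defn}
A system belongs to $\C_{k_0}$ if, for all $k\geq k_0$, all $n\in[T_{k+6},T_{k+8}]$ and all continuous $\varphi$,
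\begin{equation}\label{coalescent}
\osc_k(P^n\varphi)\leq\osc_{k+1}\varphi+\epsilon_k\|\varphi\|.
\end{equation}
It is \emph{coalescent} if it belongs to some $\C_{k_0}$.
\end{defn}

Since $P^n\varphi(x)$ depends continuously on the system, each $\C_{k_0}$ is $C^0$-closed.

\begin{prop}\label{main}
Almost every system is coalescent.
\end{prop}

\begin{proof}
Let $k$ be large and $n\in[T_{k+5},T_{k+8}]$. Put
\[
T=T_{k+2},\qquad b=b_{k+2}=T^2,\qquad K=\lceil\exp(T_k^6)\rceil,\qquad\epsilon=e^{-2T_k}.
\]
For $z\in M$ let $\tilde z$ be a nearest point of $\N_{n,b_{k+4}}$, chosen measurably. Let $\alpha_z$ be the probability vector $(P^n(\tilde z,E))_E$, indexed by the cells of level $b_{k+4}$. Let $x,y\in\N_{T+n,b_{k+4}}$ satisfy $\dist(x,y)\leq7\delta_{k+3}$. In the first three steps we prove that almost surely, for all large $k$ and all such $n,x,y$,
\begin{equation}\label{goal}
\|\EE\,\alpha_{x_T}-\EE\,\alpha_{y_T}\|\leq5\epsilon.
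\end{equation}

\begin{description}\item[Step 1] We attach a parameter to each of $K$ branches.\end{description}

Let $\mathbf u=(u^1,\ldots,u^K)$ be words of length $T$, with paths $(x^j_t)$ from $x$ and $(y^j_t)$ from $y$. Let $\hat g$ be the system obtained by setting all parameters of level $b$ to zero, and let $(\hat x^j_t)$ be the paths from $x$ under $\hat g$. By Lemma \ref{one}(a,b), both $x_t^j$ and $y_t^j$ are within
\begin{equation}\label{close}
L^T(C_02^{-b^2}+7\delta_{k+3})<s_b
\end{equation}
of $\hat x_t^j$, whatever the parameters of level $b$.

Call $\mathbf u$ \emph{marked} if for each $j$ there is $t_j\leq T-T_{k+1}$ such that $\hat x^j_{t_j}$ is $\frac12\delta_{k+1}$-solitary among the $K$ paths of $\hat g$. In this case take the least such $t_j$, and let $Q_j\in\Q_b$ contain $\hat x^j_{t_j}$. Let $\tau_j$ be the parameter attached to the letter $u^j_{t_j+1}$ and the cell $Q_j$. Put $\tau=(\tau_1,\ldots,\tau_K)$ and $R=\bigcup_jR_{Q_j}$. None of these choices depends on the values of the parameters of level $b$.

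By (\ref{close}), the points $x^j_{t_j},y^j_{t_j}$ lie in $Q_j^+$ and in no $R_{Q_{j'}}$ with $j'\neq j$, while $x^j_t,y^j_t\notin R$ for $t\neq t_j$. Now fix all parameters except $\tau$. Then $x^j_{t_j}$ and $y^j_{t_j}$ are fixed, and the next points of the two paths depend only on $\tau_j$. The end points $x_T^j,y_T^j$ are the images of these under a single map which does not depend on $\tau$. So the pairs $(x^j_T,y^j_T)$ are independent. By Lemma \ref{one}(d), the laws of $x_T^j$ and $y_T^j$ differ in total variation by at most
\begin{equation}\label{laws}
7\Lambda_bL^T\delta_{k+3}=7C_0\,2^{dT^4}L^T\,2^{-T^{60}}\leq\epsilon/4.
\end{equation}

\begin{description}\item[Step 2] We apply a law of large numbers.\end{description}

For marked $\mathbf u$, let $\kappa_z\leq\alpha_z$ be the part of $\alpha_z$ which comes from paths avoiding $R$. It does not depend on $\tau$. Define
\[
\Delta(\omega,\mathbf u)=\Big\|\frac1K\sum_{j=1}^K(\kappa_{x^j_T}-\kappa_{y^j_T})\Big\|.
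\]
We claim that for each $\mathbf u$,
\begin{equation}\label{deviation}
\lambda\{\omega\in D_k:\ \mathbf u\text{ is marked and }\Delta>\epsilon\}\leq\exp(-\epsilon^2K/32).
\end{equation}

Condition first on the parameters of levels other than $b$. These decide whether $\mathbf u$ is marked, and which parameters make up $\tau$. Then condition on all remaining parameters except $\tau$. We may assume that $\omega\in D_k$ for at least one value of $\tau$. Let $\pi$ be the measure $\pi_n$ for that value, and let $\kappa'_z$ be the restriction of $\kappa_z$ to the cells which are heavy for $\tilde z$ at that value. Then for all $z$,
\[
\|\kappa_z-\kappa_z'\|\leq\exp(-T_k^2),\qquad
|\kappa'_z|_\pi^2:=\sum_E\frac{\kappa'_z(E)^2}{\pi(E)}\leq\exp(T_k^5),
\]
and $\pi$ and $\kappa'_z$ stay fixed as $\tau$ varies.

The norm $|\cdot|_\pi$ is Euclidean, and dominates $\|\cdot\|$ by the Cauchy--Schwarz inequality. By independence, the mean distance from $\frac1K\sum_j\kappa'_{x^j_T}$ to its expectation is therefore at most $(\exp(T_k^5)/K)^{1/2}$. The same holds for $y$, and by (\ref{laws}) the two expectations differ by at most $\epsilon/4$. So the mean of $\Delta$ over $\tau$ is at most
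\[
2\exp(-T_k^2)+2\big(\exp(T_k^5)/K\big)^{1/2}+\epsilon/4\leq\epsilon/2.
\]

McDiarmid's inequality \cite{Mc} states that if a function of $K$ independent variables changes by at most $c$ when one variable is altered, then it exceeds its mean by $t$ with probability at most $\exp(-2t^2/Kc^2)$. With $c=4/K$ and $t=\epsilon/2$ this gives (\ref{deviation}).

There are at most $\exp(CT_{k+8})$ triples $(n,x,y)$. By Fubini's theorem and Markov's inequality, the set of $\omega\in D_k$ for which
\begin{equation}\label{most}
\PP\{\mathbf u\text{ is marked and }\Delta>\epsilon\}\leq\epsilon
\end{equation}
fails for some triple has measure at most $\epsilon^{-1}\exp(CT_{k+8}-\epsilon^2K/32)$. This is summable in $k$. By the Borel--Cantelli lemma and Corollary \ref{dominated}, almost surely (\ref{most}) holds for all large $k$ and all triples. Fix such an $\omega$, which also satisfies Proposition \ref{transient}.

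\begin{description}\item[Step 3] We estimate what has been discarded.\end{description}

The system $g$ is $(T_{k+1},b_{k+1})$-transient, and $\theta(T_{k+1})=\exp(-T_k^{10})$. So Lemma \ref{solitary} applies to each path $(x_t^j)_{t\leq T}$, with $S$ the set of at most $K(T+1)$ points of the others. By (\ref{close}), a $\delta_{k+1}$-solitary point for $g$ gives a $\frac12\delta_{k+1}$-solitary point for $\hat g$. Hence
\begin{equation}\label{unmarked}
\PP\{\mathbf u\text{ is not marked}\}\leq Ke^{-\sqrt T}\leq\epsilon/2.
\end{equation}

Now prolong $u^j$ by $n$ random letters. Suppose $\mathbf u$ is marked, and that the path of $\tilde z$, for $z=x^j_T$, under these letters meets $R$. Then one of $x^j_T,\ldots,x^j_{T+n}$ is within $\delta_{k+4}+\delta_{k+2}\leq2\delta_{k+1}$ of a point $x^{j'}_t$ with $j'\leq K$ and $t\leq T-T_{k+1}$. There are at most $KT$ such points. They are determined by the other words and the first $T-T_{k+1}$ letters of $u^j$. Conditioning on these and using (\ref{T1}), we get
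\begin{equation}\label{killed}
\EE\big[1_{\mathrm{marked}}\,\|\alpha_{x^j_T}-\kappa_{x^j_T}\|\big]\leq(n+1)KT\exp(-T_k^{10})\leq\epsilon/2.
\end{equation}
The same argument applies to the paths from $y$.

The vector in (\ref{goal}) is the mean over $\mathbf u$ of $\frac1K\sum_j(\alpha_{x^j_T}-\alpha_{y^j_T})$. By (\ref{unmarked}), unmarked $\mathbf u$ contribute at most $\epsilon$. By (\ref{killed}), replacing $\alpha$ with $\kappa$ costs at most $\epsilon$. By (\ref{most}) and $\Delta\leq2$, what remains is at most $3\epsilon$. This proves (\ref{goal}).

\begin{description}\item[Step 4] We match the orbits.\end{description}

Let $\dist(x',y')\leq\rho_k$, and let $x,y$ be nearest points of $\N_{T+n,b_{k+4}}$, so that $\dist(x,y)\leq7\delta_{k+3}$. To a word of length $T+n$ associate a cell as follows: follow $x$ for $T$ steps, jump from $z=x_T$ to $\tilde z$, continue for $n$ steps, and record the cell of level $b_{k+4}$ that is reached. This cell has law $\EE\,\alpha_{x_T}$, and it is within $2\delta_{k+4}$ of $x'_{T+n}$. Do the same for $y$.

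By (\ref{goal}) we can couple two words, each of law $\PP$, so that the cell for $x$ under the first equals the cell for $y$ under the second, except with probability $5\epsilon/2$. When the cells agree, $\dist(x'_{T+n},y'_{T+n})\leq5\delta_{k+4}=\rho_{k+1}$. Therefore
\[
|P^{T+n}\varphi(x')-P^{T+n}\varphi(y')|\leq\osc_{k+1}\varphi+5\epsilon\|\varphi\|.
\]
Since $5\epsilon\leq\epsilon_k$, and $T+n$ takes every integer value in $[T_{k+6},T_{k+8}]$, this is (\ref{coalescent}).
\end{proof}

\section{Finitude of physical measures and the no holes property}

The parameters play no further role. In this section $g$ is any system in $\C_{k_0}$, and we show that it satisfies the conclusions of Theorems A and C. By Proposition \ref{main}, this proves both theorems.

\begin{lemma}\label{iterate}
If $k_0\leq k<l$ and $n\geq T_{l+6}$, then
\[
\osc_k(P^n\varphi)\leq\osc_l\varphi+2\epsilon_k\|\varphi\|.
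\]
\end{lemma}

\begin{proof}
Let $l'\geq l$ be maximal with $\sum_{j=k}^{l'-1}T_{j+6}\leq n$. Adding the remainder to the last term, we write $n=n_k+\cdots+n_{l'-1}$ with $n_j\in[T_{j+6},T_{j+8}]$. Apply (\ref{coalescent}) for $j=k,\ldots,l'-1$ in turn, and use $\sum_{j\geq k}\epsilon_j\leq2\epsilon_k$.
\end{proof}

The next step follows the classical theory of equicontinuous Markov operators \cite{R}.

\begin{lemma}\label{projection}
Some subsequence of $(P^n)$ converges strongly on $C^0(M)$ to a projection
\[
\Pi\varphi=\sum_{j=1}^sh_j\int\varphi\,d\mu_j.
\]
Here the $h_j\geq0$ are continuous, and the $\mu_j$ are probabilities with disjoint supports, permuted by $P_*$. Moreover $\|P^n(\varphi-\Pi\varphi)\|\to0$ and
\begin{equation}\label{modulus}
\osc_k(\Pi\varphi)\leq2\epsilon_k\|\varphi\|
\end{equation}
for every continuous $\varphi$ and $k\geq k_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{iterate}, each sequence $(P^n\varphi)$ is equicontinuous. So the strong limit points of $(P^n)$ form a non-empty compact metrisable semigroup. Like every compact semigroup, it contains an idempotent $\Pi=\lim P^{n_i}$, where $n_i\to\infty$. This is a Markov operator commuting with $P$. The norms $\|P^n(\varphi-\Pi\varphi)\|$ do not increase, and tend to zero along $n_i$, so they tend to zero. Letting $n$ and then $l$ tend to infinity in Lemma \ref{iterate} gives (\ref{modulus}). Thus $\Pi$ is a compact projection, and has finite rank.

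If a signed measure is fixed by $\Pi_*$, so is its total variation. Hence distinct extreme points of the set $\Sigma$ of $\Pi_*$-fixed probabilities are mutually singular. As $\Pi$ has finite rank, they are finite in number, say $\mu_1,\ldots,\mu_s$, and $\Sigma$ is the simplex they span. The image under $\Pi_*$ of the Dirac mass at $x$ is $\sum_jh_j(x)\mu_j$, with $h_j\geq0$ continuous and $\sum_jh_j=1$. The identity $\Pi_*\mu_j=\mu_j$ gives $\int h_j\,d\mu_j=1$. So $h_j=1$ on $\supp\mu_j$, and the supports are disjoint.

Finally, $P_*$ maps $\Sigma$ affinely into itself, and any limit of $P_*^{n_i-1}$ on $\Sigma$ is an inverse for it. So it permutes the vertices.
\end{proof}

\begin{prop}\label{rate}
There is $C>0$, depending on $g$, such that $\|P^n(\varphi-\Pi\varphi)\|\leq Ce^{-n^\gamma}\|\varphi\|_{\Lip}$ for all $n$.
\end{prop}

\begin{proof}
Fix $k\geq k_0$ with $2\epsilon_k\leq1/10$. Take a finite continuous partition of unity $(\xi_a)$ subordinate to balls $B(z_a,\rho_k)$, so that $\|\psi-\sum_a\psi(z_a)\xi_a\|\leq\osc_k\psi$ for every $\psi$. Choose $n_1$ with $\sum_a\|P^{n_1}(I-\Pi)\xi_a\|\leq1/10$. If $\Pi\psi=0$, then
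\[
\|P^{n_1}\psi\|=\|P^{n_1}(I-\Pi)\psi\|\leq\tfrac1{10}\|\psi\|+2\osc_k\psi.
\]
Apply this to $P^{T_{l+6}}\psi$, where $l>k$, and use Lemma \ref{iterate}. We obtain
\begin{equation}\label{contract}
\|P^{n_1+T_{l+6}}\psi\|\leq\tfrac3{10}\|\psi\|+2\osc_l\psi.
\end{equation}

Let $\|\varphi\|_{\Lip}\leq1$ and $\psi_t=P^t\varphi-\Pi P^t\varphi$. For $t\geq T_{l+7}$, Lemma \ref{iterate} and (\ref{modulus}) give $\osc_l\psi_t\leq\rho_{l+1}+4\epsilon_l\leq5\epsilon_l$. Starting at $t=T_{l+7}$, apply (\ref{contract}) $T_l$ times. For large $l$ this ends before time $T_{l+8}$, so
\[
\|\psi_n\|\leq2(3/10)^{T_l}+15\epsilon_l\leq17e^{-T_l}\qquad\text{for }n\geq T_{l+8}.
\]
If $T_{l+8}\leq n<T_{l+9}$, then $T_l\geq n^\gamma$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorems A and C]
A stationary measure is fixed by $\Pi_*$, so it is a convex combination of the $\mu_j$. Hence the ergodic ones are the averages $\nu_1,\ldots,\nu_N$ of the $\mu_j$ over the cycles of $P_*$, and their supports are disjoint. If $q$ is the order of the permutation, then $P^q\Pi=\Pi$, and Theorem C follows from Proposition \ref{rate}.

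Each $\supp\nu_i$ is mapped into itself by all the maps. Any non-empty closed set with this property carries a stationary measure, and so contains one of the supports. This proves the first item of Theorem A.

Let $\varphi$ be the distance to $\bigcup_i\supp\nu_i$. Then $\Pi\varphi=0$, so $\sum_n\EE\,\varphi(x_n)<\infty$ for every $x$, by Proposition \ref{rate}. Hence $\varphi(x_n)\to0$ almost surely. The supports are disjoint and forward invariant, and the maps are Lipschitz, so the path converges to a single one, say $\supp\nu_i$.

We now use Breiman's argument \cite{Br}. For continuous $\psi$, the variables $\psi(x_{t+1})-P\psi(x_t)$ are bounded martingale differences, so their averages tend to zero almost surely. Taking a countable dense set of $\psi$, we see that almost surely all limit points of the empirical measures are stationary. They are carried by $\supp\nu_i$, so they equal $\nu_i$. This proves the second item.

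Finally, take a continuous $0\leq\varphi_i\leq1$ equal to $1$ on $\supp\nu_i$ and to $0$ on the other supports. By the second item,
\begin{equation}\label{beta}
\beta_i=\lim_{n\to\infty}P^n\varphi_i=\Pi\varphi_i.
\end{equation}
So $\beta_i$ is continuous and equals $1$ on $\supp\nu_i$. In particular $\int\beta_i\,dm>0$, and $\nu_i$ is physical. By the second item no other measure is.
\end{proof}

\section{Semi-continuity and statistical stability}

As in \cite{A}, the point is that distinct physical measures are kept apart on a scale which is uniform over the class of systems considered.

\begin{proof}[Proof of Theorem E]
By (\ref{modulus}) and (\ref{beta}), the functions $\beta_i$ of all systems in $\C_k$ satisfy $\osc_l\beta_i\leq2\epsilon_l$ for $l\geq k$. So they form an equicontinuous family. Since $2\epsilon_k<1$, the supports of two physical measures of one system are more than $\rho_k$ apart. Hence $N\leq C\rho_k^{-d}$, with $C$ depending only on $M$.

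Let $g^{(n)}\to g$ in $\C_k$. Passing to a subsequence, assume that each $g^{(n)}$ has $N'$ physical measures $\nu_i^{(n)}$, that $\nu_i^{(n)}\to\nu_i'$ weakly, and that $\beta_i^{(n)}\to\beta_i'$ uniformly. If $P$ is the operator of $g$, then
\[
P_*\nu_i'=\nu_i',\qquad P\beta_i'=\beta_i',\qquad\beta_i'\geq0,\qquad\sum_i\beta_i'=1,\qquad\int\beta_i'\,d\nu_i'=1.
\]
Thus $\beta'_i=1$ on $\supp\nu'_i$, and $\nu'_1,\ldots,\nu'_{N'}$ have disjoint supports. They are convex combinations of the physical measures $\nu_1,\ldots,\nu_N$ of $g$, and no $\nu_j$ can occur in two of them. Hence $N'\leq N$, which proves the first part.

If $N'=N$, each combination has a single term, so after relabelling $\nu_i'=\nu_i$. Since $P\beta_i'=\beta_i'$, the second item of Theorem A gives
\[
\beta_i'(x)=\lim_{n\to\infty}\EE\,\frac1n\sum_{t=0}^{n-1}\beta_i'(x_t)=\sum_j\beta_j(x)\int\beta_i'\,d\nu_j=\beta_i(x).
\]
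Every subsequence has a further subsequence of this kind, and the second part follows.
\end{proof}

\begin{thebibliography}{BNNT}

\bibitem[A]{A} M. Andersson, Robust ergodic properties in partially hyperbolic dynamics, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem[Ar]{Ar} V. Ara\'ujo, Attractors and time averages for random maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).

\bibitem[BM]{BM} P. G. Barrientos, D. Malicet, Mostly contracting random maps, preprint, 2024.

\bibitem[BNNT]{BNNT} P. G. Barrientos, F. Nakamura, Y. Nakano, H. Toyokawa, Finitude of physical measures for random maps, preprint, 2022.

\bibitem[BZ]{BZ} T. B\'enard, Z. Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

\bibitem[Be]{Be} P. Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016).

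\bibitem[Br]{Br} L. Breiman, The strong law of large numbers for a class of Markov chains, \emph{Ann. Math. Statist.} 31 (1960).

\bibitem[BK]{BK} M. Brin, Yu. Kifer, Dynamics of Markov chains and stable manifolds for random diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method, arXiv:2502.14042.

\bibitem[BR]{BR} A. Brown, F. Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

\bibitem[HM]{HM} M. Hairer, J. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).

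\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem[KH]{KH} V. Kaloshin, B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007).

\bibitem[KV]{KV} V. Kleptsyn, D. Volk, Physical measures for nonlinear random walks on interval, \emph{Mosc. Math. J.} 14 (2014).

\bibitem[M]{M} D. Malicet, Random walks on $\mathrm{Homeo}(S^1)$, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[Mc]{Mc} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem[N]{N} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem[P]{P} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).

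\bibitem[PS]{PS} Y. Peres, B. Solomyak, Absolute continuity of Bernoulli convolutions, a simple proof, \emph{Math. Res. Lett.} 3 (1996).

\bibitem[R]{R} M. Rosenblatt, Equicontinuous Markov operators, \emph{Theory Probab. Appl.} 9 (1964).

\bibitem[T]{T} M. Tsujii, Physical measures for partially hyperbolic surface endomorphisms, \emph{Acta Math.} 194 (2005).

\bibitem[W]{W} A. Wyner, The common information of two dependent random variables, \emph{IEEE Trans. Inform. Theory} 21 (1975).

\end{thebibliography}

\end{document}
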